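\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbf{L}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\numberwithin{equation}{section}
\begin{document}
\title{The long time limits of Ricci flow on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Perelman [P 2, \S 7] proved that for large $t$ the thick part of a Ricci flow with surgery is nearly hyperbolic. He identified the thin part only topologically. Here we determine the geometry at every point. We prove that all blowdown limits of the flow, lifted to the universal cover, are expanding solitons from an explicit list, and that the Seifert pieces collapse to hyperbolic orbifolds (Theorem 5.1). There is no assumption on the topology, the diameter or the base points. It follows that every such flow satisfies
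$$-\tfrac12-o(1)\le t\,\sec\le\tfrac14+o(1),\qquad -\tfrac34-o(1)\le t\,\Ric\le\tfrac16+o(1),$$
and each of its components has diameter $O(\sqrt t\log t)$. The four constants and the order of growth are optimal. The list contains inhomogeneous solitons, and they do occur. One of them forms at every torus between two hyperbolic pieces (5.4). Another forms for suitable initial metrics on the product of a surface and a circle (6.1), so the flow need not become locally homogeneous even when the manifold is geometric.

We start from the work of Bamler [B], who showed that the surgeries stop, that the curvature is $O(t^{-1})$, and that the thin part collapses along incompressible circles and tori. Lott [L 1] found the blowdown limits under the assumption that the diameter is $O(\sqrt t)$, along some sequence of times in the $\widetilde{SL}_2$ case. He recently removed this assumption for the types $\R^3$, Nil and Sol [L 2], and we quote his result for these three types. Lott and Sesum [L-S] treated torus bundles with symmetry and the thick part of the base of a warped product. Our results show that the hyperbolic orbifolds suggested in [B, Question 1.8] are the limits. They confirm three of the four curvature bounds proposed in [B, Question 1.9], and replace the lower Ricci bound $-\frac12$ by $-\frac34$. The example in section 6 answers [B, Questions 1.6, 1.7] in the negative, and disproves the diameter bound expected in [L 1, Remark 1.4] and [L 2, \S 1.4]. We do not prove that the hyperbolic structure on a Seifert base is independent of the subsequence.

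The main work concerns the long necks $T^2\times I$. There the flow resembles curve shortening in the space of flat tori, and the inhomogeneous solitons play the role of the grim reaper.

\section*{Notation and terminology}

We put $\tau=\frac12\log 2t$ and $\hat g=g/2t$, so that $\partial_\tau\hat g=-2\Ric-2\hat g$. Lengths refer to $\hat g$, except in 3.4 and where $t$ appears explicitly.

$\mathcal P$ is the space of positive quadratic forms $G$ on $\R^2$, with the metric $\frac14\mathrm{tr}(G^{-1}dG)^2$. It is the product of a line and a hyperbolic plane of curvature $-2$; the second component of $G$ is called its shape. A flat is the product of the line and a geodesic. In a suitable real basis a flat consists of the forms $\mathrm{diag}(e^{2u},e^{2v})$, and it is then the euclidean $(u,v)$-plane. We put $d_H=(1,1)/\sqrt2$ and $d_S=(1,0)$.

On an interval with evolving arclength $ds$, the subscript $s$ denotes the arclength derivative, $D$ the time derivative, and $\Box=D-\partial_s^2$. A function descends through zero if at some time it is positive at a point and negative at a point further to the right.

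We use the theorems of Angenent [A] on nonzero solutions of linear parabolic equations in one space variable. The zeros are isolated. On an interval where the solution does not vanish at the ends, their number does not increase, and it drops whenever there is a multiple zero. Shortly before a multiple zero there are at least two zeros near it.

\section{The model solutions}

{\bf 1.1} Consider $\R^2$-invariant metrics $\hat g=ds^2+e^{-2\tau}G(s,\tau)$, and let $A=\frac12G^{-1}G_s$, so that $|A|=|G_s|$. Then $\Ric(\partial_s,\partial_s)=-(\mathrm{tr}A)_s-|A|^2$, and the Ricci endomorphism along the orbits is $-A_s-(\mathrm{tr}A)A$. Let $D$ be the time derivative along the orbits moving with velocity $-(\mathrm{tr}A)\partial_s$. The Ricci flow becomes
\begin{equation} DG=\nabla_sG_s,\qquad D(ds)=-(1-|G_s|^2)\,ds;\end{equation}
compare [L-S, \S 3]. If $G$ lies in a flat, we write it as a plane curve $\gamma=(u,v)$ and put $w=\gamma_s$. Then
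\begin{equation} \Box\gamma=0,\qquad \Box w=(1-|w|^2)w,\qquad D(ds)=-(1-|w|^2)\,ds.\end{equation}

{\bf 1.2} Let $d$ be a unit vector, $0<a\le1$ and $c=\sqrt{1-a^2}$. The system (1.2) has the following solutions:
$$\LL(d):\quad \gamma=sd,$$
$$\SS(d,a):\quad \gamma=\Big(a\tau+\frac1a\log\cosh as\Big)d+\frac ca\arctan(\sinh as)\,d^\perp .$$
We call the first one a line. For the second one $D=\partial_\tau-a\tanh(as)\partial_s$, and
\begin{equation} w=\tanh(as)\,d+c\sech(as)\,d^\perp,\qquad w_s=ad-a\tanh(as)\,w.\end{equation}
This curve spans a strip of width $\pi c/a$.

We use the same names for the metrics $ds^2+e^{2u}dx_1^2+e^{2v}dx_2^2$ on $\R^3$. They are expanding solitons: by 1.1 and (1.3) we have $\Ric+\hat g+\frac12\mathcal L_X\hat g=0$ for
$$X=(w_1+w_2-a\tanh as)\,\partial_s+\sum_i(ad_i-1)x_i\partial_{x_i},$$
where $a=0$ in the case of a line. The lines are homogeneous, and include $\HH^3=\LL(d_H)$, $\HH^2\times\R=\LL(d_S)$ and Sol. Also $\SS(d_S,1)=\HH^2\times\R$. The solitons $\SS(d_H,a)$, and $\SS(d_S,a)$ with $a<1$, are not homogeneous. Indeed, they are asymptotic to $\HH^3$ or $\HH^2\times\R$ at both ends, and have different curvature at $s=0$. (For other inhomogeneous expanders with this symmetry see [R], [T].)

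{\bf 1.3 Lemma.} {\it On $\LL(d)$, $\SS(d_H,a)$ and $\SS(d_S,a)$ we have $-1\le\sec\le\frac12$ and $-\frac32\le\Ric<\frac13$. On $\SS(d_H,a)$ at $s=0$ we have $\Ric(\partial_s,\partial_s)=-(1+\sqrt2a-a^2)$.}

{\it Proof.} The curvature operator is diagonal, with entries $-(w_i'+w_i^2)$ and $-w_1w_2$. With $m=\sqrt{1-|w|^2}$, the curve $(w,m)$ moves on the unit sphere with speed $m$. Hence $|w_i'|\le m\sqrt{1-w_i^2}\le1-w_i^2$. For the solitons $\SS$ in question $d_i\ge0$, so $w_i'\ge-|w_i|$ by (1.3); for lines $w'=0$. This proves the bounds for $\sec$, and the lower bound for $\Ric$ along the orbits. Next,
$$-\Ric(\partial_s,\partial_s)=w_1'+w_2'+|w|^2\le\sqrt2\,m+1-m^2\le\tfrac32 .$$
By (1.3) this expression is nonnegative, and has the stated value at $s=0$.

The other two eigenvalues of $-\Ric$ are $w_i^2+w_1w_2$ for a line. They are $\frac a{\sqrt2}+(1-\frac a{\sqrt2})(w_i^2+w_1w_2)$ for $\SS(d_H,a)$. For $\SS(d_S,a)$ they are $a\sech^2as+w_1^2+w_1w_2$ and $w_2^2+(1-a)w_1w_2$. Since $w_i^2-|w_1w_2|\ge\frac{1-\sqrt2}2$, all of them exceed $-\frac13$.

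\section{Eternal solutions in the plane}

{\bf 2.1} In this section we consider solutions of (1.2) on $\R\times\R$, with complete metrics $ds$, and with $w$ and all its derivatives bounded. Any sequence of translates of such a solution has a convergent subsequence. The solutions obtained in this way will be called its limits.

{\bf Proposition.} {\it Suppose that for some unit vector $d$ and some $C<\infty$

(a) $w\cdot e$ does not descend through zero for any $e$ with $e\cdot d>0$, and

(b) at each time the set $\{|w|<1/5\}$ has length at most $C$.

\noindent Then the solution is a line or a translate of some $\SS(d,a)$.}

Both assumptions pass to limits. We write $U=\gamma\cdot d$ and $V=\gamma\cdot d^\perp$.

{\bf 2.2} Since $\Box(|w|^2-1)\le-2(|w|^2-1)$ for all negative times, we have $|w|\le1$. Put $m=\sqrt{1-|w|^2}$. Then $\Box m^2=2|w_s|^2-2|w|^2m^2$. If $m$ vanishes somewhere, then by the strong maximum principle and uniqueness the solution is a line. So assume $m>0$, and put
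$$T=(w,m)\in\mathbb S^2,\qquad k=|T_s|,\qquad Q=m^2-k^2,\qquad q=Q/m .$$
Then
\begin{equation}\Box m=m^3-q,\qquad \Box T=m^2T-q\,e_3.\end{equation}
Let $Z=T_{ss}+k^2T-\frac{m_s}mT_s$. Using $D\partial_s=\partial_sD+m^2\partial_s$, we compute
$$\Box m^2=2m^4-2Q-2m_s^2,\qquad \Box k^2=4m^2k^2-2q_sm_s-2|T_{ss}|^2,$$
$$|T_{ss}|^2=k^4+|Z|^2+\frac{2kk_sm_s}m-\frac{k^2m_s^2}{m^2}=k^4+|Z|^2+m_s^2-q_sm_s .$$
Therefore
\begin{equation}\Box Q=2Q^2-2Q+2|Z|^2.\end{equation}
The function $Q$ is bounded, because $m^2$ is nonnegative and has bounded second derivative. Hence $Q\ge0$ by the maximum principle. (This is a gradient estimate of the type found by Modica [M].)

If $Q\equiv0$, then $Z\equiv0$, so $T$ runs along a great circle with speed $m$. Then $m=a\cos\phi$ with $\phi_s=m$, and $w$ has the form (1.3) for some unit vector in place of $d$. In this case $\int m\,ds=\pi$.

{\bf 2.3 Lemma.} {\it Suppose that $p=w\cdot e\ge0$, and that $p$ does not vanish identically on any time slice of any limit. Then the solution is a line.}

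{\it Proof.} By compactness and the strong maximum principle, $p\ge c_0>0$. Suppose $m>0$, and put $n=m/p$ and $L=\Box-2(p_s/p)\partial_s$. By (2.1) we have $Ln\le0$, and $L(1/p)=-pn^2\le-c_0n^2$. As in [E-H], we apply the maximum principle to $(\tau-\tau_0)n^2+1/(c_0p)$, and get $(\tau-\tau_0)n^2\le c_0^{-2}$. Letting $\tau_0\to-\infty$ gives a contradiction.

{\bf 2.4} {\it Proof of the proposition when $\int|V_s|\,ds$ is bounded in time.} By (b), $U_s$ does not vanish identically on any slice of any limit. By (a) and [A], its zeros are simple and have $U_{ss}>0$, so there is at most one at each time. By compactness $U_{ss}\ge a_0>0$ at the zeros. Thus a zero moves with bounded speed, and exists either always or never. In the latter case Lemma 2.3 applies.

In the former case call the zero the tip. By Lemma 2.3, limits taken at points whose distance from the tip tends to infinity are lines, necessarily with $w=\pm d$. So $m\to0$ and $|U_s|\to1$ uniformly as this distance grows.

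Let $\zeta=U-\min U$, $\kappa=a_0/2$ and $B=e^{-\kappa\zeta}$. Since $\frac d{d\tau}\min U\ge a_0$, we have $\Box B\ge\kappa^2B$. Choose $R$ so that $m^2\le\kappa^2/2$ and $|U_s|\ge\frac12$ on $\{\zeta\ge R\}$. On this set $m-\e|U_s|$ is a subsolution of $\Box-m^2$, and it is negative beyond a bounded distance from the tip. Comparison gives
$$m-\e|U_s|\le\big(e^{\kappa R}+C_\e e^{-\kappa^2(\tau-\tau_0)/2}\big)B,\qquad\tau\ge\tau_0 .$$
Letting $\tau_0\to-\infty$ and then $\e\to0$, we get $m\le Ce^{-\kappa\zeta}$.

It follows that $\Lambda(\tau)=\int m\,ds$ is bounded, and passes to limits taken at the tip. By (2.1), $\Lambda'=-\int q\,ds\le0$. A limit at the tip for $\tau\to-\infty$ has constant $\Lambda$, hence $Q\equiv0$. Thus $\Lambda(-\infty)=\pi$. On the other hand $\Lambda\ge\int k\,ds\ge\pi$, because $T$ joins the antipodal points $(\mp d,0)$. So $\Lambda\equiv\pi$ and $Q\equiv0$, and the solution is $\SS(d,a)$.

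{\bf 2.5} {\it The general case.} Taking $e$ close to $\pm d^\perp$ in (a), we see that $V_s$ does not change sign on any slice. By the strong maximum principle, either $V_s\equiv0$, which is covered by 2.4, or we may assume that $V_s>0$. Then (a) says that $\theta=\arctan(U_s/V_s)$ is nondecreasing in $s$.

Its limits $\theta_\pm$ at $s=\pm\infty$ do not depend on time. Indeed, in a limit of the solution for $s\to\pm\infty$ the vector $w$ has a single direction at each time. Hence $w\times Dw=0$ there, while $w\not\equiv0$ by (b). If $\theta_+-\theta_-<\pi$, then $w\cdot e\ge c_0|w|$ for some $e$, and Lemma 2.3 applies.

So let $\theta_\pm=\pm\pi/2$. The curve bounds a shrinking convex region, which loses area at the rate $\int|w|^2d\theta\le\pi$. We show that this region lies in a strip, adapting an argument of Wang [W] for curve shortening. First,
\begin{equation}\frac d{d\tau}\min U+\int|w|^2d\theta\ge c_0>0.\end{equation}
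Otherwise both terms tend to zero along a sequence of times, and there are points at those times where $|w|\to0$. A limit at these points has $V_s\equiv0$. By 2.4 it has a tip with $U_{ss}>0$, which is a contradiction.

Let $h(r,\tau)$ be the width of the region at the height $U=r$. It is concave and increasing in $r$, and $h=o(r)$ as $r\to\infty$. On each arm of the curve, $V$ as a function of $U$ satisfies $V_\tau=U_s^2V_{UU}$. Hence $h_{rr}\le h_\tau\le0$. Normalize $\min U=0$ at $\tau=0$. For $T>0$ let $\ell_T=-\min U(\cdot,-T)$ and $h_T=h(0,-T)$.

The bound for the loss of area gives $h(\sqrt T,-T)\le h(\lambda\sqrt T,0)+\pi\sqrt T/(\lambda-1)$ for every $\lambda>1$. Hence $h(\sqrt T,-T)=o(\sqrt T)$. The area lost during $[-T,0]$ above the height $\sqrt T$ is at most $\int h_r(\sqrt T,\tau)d\tau\le\sqrt T\,h(\sqrt T,-T)$. The same bound holds for the area lost between the heights $0$ and $\sqrt T$. Below the height $0$ the loss is at most $\ell_Th_T$. Thus (2.3) implies that $\ell_Th_T\ge c_1T$ for large $T$.

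Now consider the area lost during $[-2T,-T]$ between the heights $0$ and $\sqrt T$. By concavity it is at least $\sqrt T\,(h_{2T}-h_T(1+\sqrt T/\ell_T))$, and at most $Th_{2T}/\ell_T$. Since $\sqrt T/\ell_T\le Ch_T/\sqrt T\to0$, we obtain
$$h_{2T}\le h_T\big(1+Ch_T/\sqrt T\big).$$
So $h_T/\sqrt T$ decays geometrically along $T=2^j$, and then the same inequality shows that $h_T$ is bounded. Finally, $h(r,\tau)\le h_T(1+|r|/\ell_T)$ for $\tau\ge-T$, and $\ell_T\to\infty$. Thus $h$ is bounded, and 2.4 completes the proof.

\section{Limits of dimension two and three}

{\bf 3.1} We recall Theorems 1.1 and 1.4 of [B]. A Ricci flow with surgery on a closed oriented 3-manifold, with normalized initial data and sufficiently fine cutoff, has only finitely many surgeries. After that it satisfies $|Rm|\le C/t$, and its components are aspherical. By scaling, this also covers smooth solutions defined for all positive times.

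Let $M$ be a component. In sections 3 and 4 we assume that $M$ is not hyperbolic and not of type $\R^3$, Nil or Sol. Then for each $\mu>0$ and all large $\tau$, $M$ is divided by incompressible tori into pieces of three kinds.

(i) Truncations of the hyperbolic pieces of $M$, on which the metric approaches the hyperbolic one.

(ii) Seifert pieces of diameter at most $B(\mu)$, whose fibres have length tending to zero. The metric approaches one that is invariant under the rotation of the fibres. The geodesic curvature of the fibres and the curvature of the base are bounded by $B(\mu)$. Each base has area at least $B(\mu)^{-1}$, and their total area is bounded by a constant independent of $\mu$.

(iii) Pieces equal to $T^2\times I$ or doubly covered by it. There the metric is $\mu$-close in $C^{[1/\mu]}$ to a $T^2$-invariant one, whose orbits have diameter less than $\mu$ and second fundamental form bounded by $B(\mu)$.

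The pieces are $\pi_1$-injective, so the lifts of $\hat g$ to the universal cover are uniformly noncollapsed. Thus Hamilton's compactness theorem applies to the lifted flows.

{\bf 3.2} Let $\de(x,\tau)$ be the least $r$ such that the loops at $x$ of length at most $r$ generate a subgroup of $\pi_1M$ which is not virtually cyclic. For fixed $\mu$ it is bounded away from zero on the pieces (i) and (ii), where balls of a definite size lie in solid tori. On the pieces (iii) it is comparable to the diameter of the orbits. In particular, where $\de$ is small, it changes by a bounded factor over a bounded distance in space-time.

{\bf 3.3 Proposition.} {\it Suppose that $\tau_k\to\infty$ and that $\de(x_k,\tau_k)$ is bounded away from zero. Then along a subsequence one of the following holds.

(a) $(M,\hat g(\tau_k),x_k)$ converges to a hyperbolic piece, and the lifted flows converge to $\HH^3$.

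(b) $(M,\hat g(\tau_k),x_k)$ collapses to a complete orbifold of finite area and curvature $-1$, and the lifted flows converge to $\HH^2\times\R$. The logarithm of the length of the regular fibres becomes constant on bounded sets.}

{\bf 3.4} {\it Proof.} Every ball of fixed radius about $x_k$ misses the pieces (iii) if $\mu$ is small. If it lies in (i), we get (a), which is [P 2, 7.3]. Otherwise the rescaled flows collapse, for all $t\in(0,\infty)$, to a complete connected 2-orbifold $\Sigma$ of area $A(t)\le A_0t$. The limit of the lifted flows has the local form $g+e^{2v}(d\theta+\alpha)^2$. Here $g$ and $v$ are defined on $\Sigma$, and $\omega=e^v*d\alpha$ is defined up to sign. Let $K$ be the curvature of $g$.

Apply 3.1 with one fixed $\mu$. It shows that the Killing field $X=\partial_\theta$ satisfies $|\nabla X|\le Ct^{-1/2}|X|$; on the pieces (iii) it is a limit of translations. Since $\nabla^2X=Rm*X$, the quantities $K,\nabla v,\omega$ and all their derivatives obey uniform scale invariant bounds. As the area is finite, this justifies all integrations by parts below.

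After modification by the flow of $-\nabla v$, the equations are (see [L 1, \S 4])
$$\partial_tg=(\omega^2-2K)g+2\,dv\otimes dv,\qquad\partial_tv=\triangle v-\omega^2/2 .$$
The number $\kappa=-2\int K$ does not depend on $t$, since the variation of $K\,dA$ is a divergence. For $E=\int|\nabla v|^2$ and $E_\omega=\int\omega^2$ we have
\begin{equation} A'=\kappa+E+E_\omega,\qquad E'=\int\omega^2\triangle v-2(\triangle v)^2-|\nabla v|^4\le\frac{CE_\omega-E^2/A_0}t .\end{equation}

We use Lott's version [L 1, \S 4] of the expanding entropy of [F-I-N]. For probability densities $\rho=e^{-\phi}$ on $\Sigma$, with $\phi$ and all its derivatives bounded, put
$$\mathcal F=\int\big(|\nabla\phi|^2+2K-|\nabla v|^2-\tfrac12\omega^2\big)\rho,\qquad\mathcal N=\int\rho\log\rho,\qquad q=\frac12\int\omega^2\rho,$$
and $W=t\mathcal F+\mathcal N+\log t$. The backward evolution $\partial_t(\rho\,dA)=-\triangle\rho\,dA$ preserves this class of densities. Under it, $e^{-\phi-v}$ solves the three-dimensional conjugate heat equation, and the formula of [P 1, \S 1] gives $\mathcal F'=2\int|\Ric+\Hess(\phi+v)|^2\rho$. The horizontal trace of this tensor is $2K-\omega^2-|\nabla v|^2+\triangle\phi$. Its integral against $\rho$ is $\mathcal F-q$, which also equals $\mathcal N'$. Hence
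$$\mathcal F'\ge(\mathcal F-q)^2,\qquad W'\ge t(\mathcal F-q+1/t)^2+q .$$
The first inequality gives $\mathcal F\ge-1/t$, since otherwise $\mathcal F$ would blow up at a positive earlier time. By Jensen's inequality,
\begin{equation} W\ge-1-\log(A/t).\end{equation}
So the infimum $W_0$ of $W$ over all densities and times is finite. Moreover, by monotonicity, $A/t$ is bounded away from zero for $t\le1$. Thus $W(1/A)$ is bounded for $t\le1$.

We claim that $E_\omega$ tends to zero on average as $t\to0$. Take $\rho$ and $t_0$ with $W\le W_0+\e$, and evolve $\rho$ backward. Then $W\le W_0+\e$ for all $t\le t_0$, and $\int_0^{t_0}q\,dt\le\e$. Let $\Sigma_\e=\{\rho<\e/A\}$. The functional $\mathcal F$ is convex in $\rho$. The convexity of $\rho\log\rho$, with the gain computed on $\Sigma_\e$, gives
$$W_0\le W\big((1-\e)\rho+\e/A\big)\le(1-\e)W(\rho)+\e W(1/A)-\e\Big(\log\frac1{2\e}-1\Big)\frac{|\Sigma_\e|}A .$$
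So $|\Sigma_\e|/A\le C/|\log\e|$ for small $t$, whence $E_\omega\le C/|\log\e|+2A_0tq/\e$. Since $\e$ is arbitrary, $\int_t^{2t}E_\omega\,dt/t\to0$ as $t\to0$.

As $E$ is bounded, (3.1) now shows that $E\to0$ and $A/t\to\kappa$ as $t\to0$. In particular $\kappa>0$. By (3.2) and monotonicity, $W_0\ge-1-\log\kappa$. For the constant density this inequality reads
$$\Big(\log\frac A{\kappa t}+\frac{\kappa t}A-1\Big)+\frac tA\Big(E+\frac{E_\omega}2\Big)\le0 .$$
Both terms are nonnegative, so $E=E_\omega=0$ and $A=\kappa t$. The constant density then minimizes $W$, and its first variation shows that $K$ is constant. Thus $K=-1/2t$.

Finally, truncations of $\Sigma$ correspond to Seifert submanifolds of $M$ with incompressible boundary. Their lifts are their universal covers, so the lifted limit is $\HH^2\times\R$ itself.

\section{The structure of necks}

{\bf 4.1} We first reduce the flow, where $\de$ is small, to one space variable. Use 3.1 with $\mu=1/100$ at a large integer time $n$. Take a piece (iii), passing to its double cover if necessary, with the coordinates $(s,x)$, $x\in T^2$, of the invariant metric. On each slab of length one, after a linear change of $x$, the metrics $\hat g(\tau)$ with $|\tau-n|\le1$ are uniformly equivalent to the euclidean metric. They have bounded derivatives up to order $50$, and they are periodic with respect to a lattice whose fundamental domain has diameter $O(\de)$.

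A periodic function differs from its average over $x$ by $O(\de)$ times its gradient. Hence the average of $\hat g$ is $O(\de)$-close to $\hat g$ in $C^{40}$, and it solves the flow equation up to $O(\de)$.

The same remark applies to the transition map between the coordinates chosen at times $n$ and $n+1$, which is equivariant and has bounded derivatives. It is therefore $O(\de)$-close to a map $(s,x)\mapsto(\psi(s),Lx+\chi(s))$, where $L$ identifies the two lattices. We identify the intervals by $\psi$, and interpolate $ds$, $D$ and $G$ in time. This gives a family of intervals and a map $G$ to the space $\mathcal P$ of forms on $H_1(T^2,\R)$, such that
\begin{equation} DG=\nabla_sG_s+O(\de),\qquad D(ds)=-b\,ds,\qquad b=1-|G_s|^2+O(\de).\end{equation}
The errors are measured in $C^{20}$, and the derivatives of $G$ up to this order are bounded. For a function $\varphi$ on $\mathcal P$ with bounded gradient,
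\begin{equation}\Box\varphi(G)=-\Hess\,\varphi(G_s,G_s)+O(\de).\end{equation}

{\bf 4.2} Now let $\mu$ be a new small parameter. In this section and in 5.3--6.3, $o(1)$ denotes a quantity that can be made arbitrarily small by first taking $\mu$ small and then restricting to late times.

By 3.3 and the Margulis lemma, at late times each point with $\mu^3\le\de\le\sqrt\mu$ lies either in an approximate cusp of a hyperbolic piece, or over an approximate cusp or collar of a hyperbolic orbifold. In such a region $G$ is $o(1)$-close in $C^2$ to the corresponding model. Indeed, the displacement of a lattice vector $\xi$ of length $O(\de)$ is $e^{-\tau}G(\xi)^{1/2}(1+O(\de))$. These displacements determine $G$ in $C^0$, and we can interpolate.

So every point with $\de\le\mu^2$ lies in a unique interval, called a neck, on which $\de=O(\mu)$, and whose two ends are of the following types.

(H) The end lies in a cusp of a hyperbolic piece, at the place where $e^{-2\tau}\sqrt{\det G}=\mu^2$.

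(S) The end lies over a cusp or a collar, at the place where $e^{-\tau}\sqrt{\det G/G(f)}=\mu$. Here $f$ is the class of the fibre.

Near an end, $\nabla_sG_s=o(1)$. The outward derivative of $G$ is $o(1)$-close to $d_H$ in case (H), and to $d_S$ in case (S), taken in a flat for which $f$ is the second basis vector. Hence the ends move smoothly and with bounded speed, and keep their type and their class $\pm f$.

A neck can be followed forward or backward in time until the minimum of $\de$ on it reaches $\mu^2$. At such a moment it is an approximate collar. Let $\xi$ complete $f$ to a lattice basis and be shortest at the core. In the flat defined by $(\xi,f)$, the curve $G$ is then $o(1)$-close in $C^2$ to $(\log\cosh s,0)+\mathrm{const}$. Fix a late time $\tau(\mu)$. Call a neck young if it is born in this way after $\tau(\mu)$, and old if it exists from $\tau(\mu)$ to infinity. There are finitely many old necks, and eventually every neck is young or old.

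{\bf 4.3} We assign to each neck a flat $F$ and a lattice basis $\xi_1,\xi_2$. For a young neck these are the ones just described. For an old neck we take any basis, and choose $F$ as follows.

At an end (H) the shape of $G$ is $o(1)$-close to a marked cusp shape. These form a discrete set, so the shape stays near one point $z$. At an end (S) let $z$ be the ideal point defined by $f$. Thus the two ends give two points $z_\pm$, and we take $F$ over a geodesic passing through both. In either case the types of the ends define constant unit vectors $d_\pm$ in $F$. We choose the coordinates $(u,v)$ so that $d_+$, the vector of the right end, is $d_H$ or $d_S$. Put
$$\sigma=e^{-\tau}\big(G(\xi_1)+G(\xi_2)\big)^{1/2},\qquad Y=\big(1+\mathrm{dist}^2(G,F)\big)^{1/2}-1 .$$

{\bf Claim.} {\it At the ends of a young neck, and eventually at the ends of an old one, $Y=o(1)$, the outward derivative of $G$ is $d_\pm+o(1)$, and $\sigma\le C\mu$. For an old neck $C$ depends only on $z_\pm$ and the basis.}

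For the type (H) this is clear. For the type (S), write the shape as $x+iy$ in the upper half-plane, with $z=\infty$ and with $F$ lying over $\{x=0\}$. By 4.2, the value of $G$ at the end moves with velocity $d_S+o(1)$. So $y'/y=1+o(1)$ and $x'/y=o(1)$, whence
$$(x/y)'=-(1+o(1))\,x/y+o(1).$$
Thus $x/y$ becomes and remains $o(1)$. The bound for $\sigma$ follows, because $e^{-\tau}G(f)^{1/2}\to0$ and $e^{-\tau}G(f)^{1/2}y=\mu$.

{\bf 4.4 Lemma.} {\it (a) For a fixed small $\mu$ all necks have length $O(\tau)$.

(b) On a young neck $\sigma=o(1)$ and $Y=o(1)$ everywhere. The same holds at late times on an old neck whose data $z_\pm,\xi_1,\xi_2$ do not depend on $\mu$.}

{\it Proof.} The functions $\log\sigma+\tau$ and $Y$ are convex on $\mathcal P$ and have bounded gradients. Also $\de\le C\sigma$ and $\de=O(\mu)$. So (4.2) gives
\begin{equation}\Box\sigma\le-\sigma/2,\qquad\Box(Y+C\sigma)\le-\Hess\,Y(G_s,G_s)-\de\le0.\end{equation}
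This proves the assertions on $\sigma$, and the assertion on $Y$ for young necks.

For $\beta=|G_s|^2-1$, (4.1) gives $\Box\beta\le-2\beta+O(\de)$. Hence $\beta\le o(1)$ and $b\ge-\frac18$, on old necks after some time. For a suitable $C$ the function $\Theta=\beta_++C\sigma$ satisfies
$$\Box\Theta\le-\Theta/4,\qquad b\ge-\Theta .$$
Therefore $\frac d{d\tau}\int\Theta\,ds\le-\frac18\int\Theta\,ds+C$, where $C$ accounts for the ends. So $\int\Theta\,ds$ is bounded. The distances $s_\pm$ to the ends then satisfy $Ds_\pm\le C$, and so does the length. This proves (a).

It remains to estimate $Y$ on an old neck as in (b). At late times the last constant $C$ is independent of $\mu$. For a fixed small $\kappa$, the functions $e^{-\kappa s_\pm}$ are therefore supersolutions of $\Box+\frac14$. Comparison gives
$$\Theta\le o(1)\,(e^{-\kappa s_+}+e^{-\kappa s_-})+C'e^{-\tau/4}.$$
Let $y=(Y+C\sigma-\eta)_+$, where the constant $\eta=o(1)$ is such that $y$ vanishes at the ends. Then $y$ is a subsolution, and $y^2\le s_\pm\int y_s^2$. Hence
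$$\frac d{d\tau}\int y^2\le-2\int y_s^2+\int\Theta y^2\le-\int y_s^2+C'e^{-\tau/4}\int y^2 .$$
So $\int y^2$ is bounded and $\int y_s^2$ is integrable in time. Now $\sup y^4\le4\int y^2\int y_s^2$, and $\sup y$ does not increase. Thus $\sup y\to0$.

{\bf 4.5 Proposition.} {\it If $\tau_k\to\infty$ and $\de(x_k,\tau_k)\to0$, then along a subsequence the lifted flows converge to a line, or to $\SS(d_H,a)$, or to $\SS(d_S,a)$.}

{\it Proof.} After passing to a subsequence we are in one of two cases.

(A) The points lie in a single old neck, on which $\min\de\to0$. It then gives an old neck for every smaller $\mu$, with the same $z_\pm$.

(B) For every small $\mu$, the points with large $k$ lie in young necks.

Indeed, unless the birth times tend to infinity, infinitely many of the points lie in one neck that lives forever. If $\min\de$ does not tend to zero on it, then (B) holds.

By 3.2, the distance from $(x_k,\tau_k)$ to the ends, and to the birth and death of the neck, tends to infinity. After linear changes of the basis, we can pass to a limit. It is an eternal solution of (1.1), and it describes the limit of the lifted flows. By 4.4 it lies within $o(1)$ of a flat. Letting $\mu\to0$, we see that it lies in a flat. Let $w$ be as in 1.1. We verify the assumptions of 2.1 with $d=d_+$.

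Let $\gamma$ be the nearest point projection of $G$ to $F$. Fix a unit vector $e$ with $e\cdot d_+>0$ and $e\cdot d_-\ne0$, and put $p=\gamma\cdot e$. In Fermi coordinates about $F$ the hyperbolic factor has the metric $dy^2+\cosh^2(\sqrt2y)\,dx^2$, and one checks that $|\Hess\,x|\le\Hess\,y^2$ as quadratic forms. By (4.2) and (4.3),
$$|\Box p|\le-C\,\Box(Y+C\sigma).$$
Let $\tilde p$ solve $\Box\tilde p=0$, with $\tilde p=p$ at the ends and at an initial time. This time is the birth in case (B), and a fixed late time in case (A). By the maximum principle and 4.4, $|\tilde p-p|=o(1)$. By parabolic estimates and interpolation, $\tilde p-p$ is $o(1)$ in $C^1$ up to the ends, and in $C^2$ in the interior.

The function $P=\tilde p_s$ satisfies the exact equation
\begin{equation} D(P\,ds)=P_{ss}\,ds.\end{equation}
It does not vanish near the ends, and it is positive at the right end. So the number of its zeros does not increase. In case (B) there is exactly one zero, since this is so for the collar.

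{\it Assumption (a).} Suppose that $w\cdot e$ descends through zero. For small $\mu$, so does a limit of the functions $P$. By [A] this limit has, at some time, a zero with negative derivative. Thus, for all large $k$, the function $\tilde p$ has a local maximum with $P_s\le-c_0$ during a time interval of fixed length near $\tau_k$.

In case (B) this is impossible. In case (A) the zeros of $P$ are eventually simple and constant in number, and the critical values of $\tilde p$ change at the rate $P_s$. Each local maximum decreases, and it stays above the next local minimum to its right, which increases. So $|P_s|$ is integrable in time along each local maximum, which is a contradiction. By continuity, (a) also holds for those $e$ with $e\cdot d_-=0$.

{\it Assumption (b).} Choose two orthonormal vectors $e$ as above, and let $P_1,P_2$ be the corresponding functions. Put $\psi=\frac12-|P_1|-|P_2|$. Near the ends $\psi<0$. Where $\psi>0$ we have $|G_s|\le\frac12+o(1)$, because the component of $G_s$ normal to $F$ is $o(1)$ by 4.4 and interpolation. So $b\ge\frac12$ there. By (4.4) and Kato's inequality,
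$$\frac d{d\tau}\int\psi_+ds\le-\frac12\int_{\psi>0}b\,ds+2\sum_i\sum_{P_i=0}|(P_i)_s|\le-\frac12\int\psi_+ds+C .$$
Hence $\int\psi_+ds$ is bounded, uniformly in $k$. Where $|G_s|<\frac15$ we have $\psi\ge\frac16$, and (b) follows.

Proposition 2.1 now completes the proof.

\section{Long time behavior}

{\bf 5.1 Theorem.} {\it Consider a Ricci flow with surgery on a closed oriented 3-manifold, as in 3.1, and let $M$ be a component that remains after the last surgery. For any $x_k\in M$ and $t_k\to\infty$, a subsequence of the pointed flows $t_k^{-1}g(t_kt)$, $0<t<\infty$, lifted to the universal cover, converges smoothly to an expanding soliton solution. The soliton is one of the following:

(a) flat $\R^3$ or Nil, which occur only if $M$ has that Thurston type;

(b) a homogeneous soliton $\LL(d)$;

(c) $\SS(d_H,a)$ with $0<a\le1$, or $\SS(d_S,a)$ with $0<a<1$.

\noindent Every two-dimensional pointed Gromov-Hausdorff limit of $(M,t^{-1}g(t))$ is a complete orbifold of finite area and curvature $-\frac12$. The diameter of $(M,g(t))$ is $O(\sqrt t\log t)$.}

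{\it Proof.} If $M$ is hyperbolic, then $\hat g$ converges to a hyperbolic metric [B, Theorem 1.4(a)]. If $M$ has type $\R^3$, Nil or Sol, then by [L 2, Theorem 1.1] the manifolds $(M,t^{-1}g(t))$ converge to a point, a circle or an interval, and the lifted flows converge to the corresponding homogeneous soliton.

In all other cases we apply 3.3 and 4.5. To bound the diameter, fix a small $\mu$. By 3.1, used with a much smaller parameter, the complement of the necks is covered by a bounded number of unit balls. So the number of necks is bounded as well, and 4.4(a) applies.

{\bf 5.2 Corollary.} {\it For every $\e>0$ and all sufficiently large $t$,
$$-\tfrac12-\e\le t\,\sec\le\tfrac14+\e,\qquad-\tfrac34-\e\le t\,\Ric\le\tfrac16+\e$$
everywhere on $M$. None of the four constants can be improved.}

Indeed, the bounds follow from the theorem, Lemma 1.3, and the fact that the Nil soliton has $-\frac14\le t\sec\le\frac1{12}$ and $|t\,\Ric|\le\frac16$. The constants $-\frac12,\frac14,\frac16$ are attained by $\HH^2\times\R$, Sol and Nil. The constant $-\frac34$ is dealt with in 5.4.

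{\bf 5.3} We now determine the parameter $a$. Consider a neck as in 4.5(A), with $d_+=d_-=d$. Put $U=\gamma\cdot d$ and $V=\gamma\cdot d^\perp$.

{\bf Lemma.} {\it Suppose that at the two ends $V$ eventually stays within $o(1)$ of fixed compact intervals $J_\pm$. Then at late times $U$ has exactly one critical point. Every limit at this point is a soliton $\SS(d,a)$ whose width $\pi c/a$ equals $|V_+-V_-|$ for some $V_\pm\in J_\pm$.}

{\it Proof.} Let $\tilde U,\tilde V$ be the solutions of the heat equation constructed from $U,V$ as in 4.5. By the maximum principle $\tilde V$ is bounded, and so is $V$. Therefore all limits in the neck are lines with $w=\pm d$, or solitons $\SS(d,a)$ with $a\ge a_0>0$. It follows that at late times $U_{ss}\ge a_0/2$ wherever $|U_s|$ is small. So each of $U$ and $\tilde U$ has exactly one critical point, and $\frac d{d\tau}\min\tilde U\ge a_0/3$.

As in 2.4, the function $B=\exp(-\kappa(\tilde U-\min\tilde U))$ is a supersolution of $\Box$ for a small $\kappa$. Apply the maximum principle on each side of the critical point. We get $\mathrm{dist}(\tilde V,J_\pm)\le o(1)+CB$, where $C$ is independent of time. Now pass to the limit, let $s\to\pm\infty$, and then let $\mu\to0$.

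{\bf 5.4 Corollary.} {\it Suppose that a torus of the geometric decomposition of $M$ has hyperbolic pieces on both sides. Let $\lambda$ be the distance between the two cusp shapes, identified by the gluing map, in the upper half-plane of curvature $-1$. Then for every initial metric, the lifted blowdown flows based at the thinnest cross-section of the corresponding neck converge to $\SS(d_H,a)$, where
$$a=\big(1+\lambda^2/2\pi^2\big)^{-1/2}.$$}

{\it Proof.} The region between the two pieces has abelian fundamental group, so it contains no Seifert piece with hyperbolic base. By 3.3 it is a single neck as in 4.5(A), with both ends of type (H). The function $\sqrt2\,U$ is the logarithm of the area of the cross-section for $g$. The points $z_\pm$ are the two cusp shapes, and their distance in $\mathcal P$ is $\lambda/\sqrt2$. Lemma 5.3, with $J_\pm$ single points, gives $\pi c/a=\lambda/\sqrt2$, which proves the corollary.

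By 1.3, every such flow has $\liminf\, t\min\Ric\le-\frac12(1+\sqrt2a-a^2)<-\frac12$. For $\lambda=\sqrt2\pi$ the bound equals $-\frac34$. The cusp shapes of finite volume hyperbolic manifolds are dense [N], [D-P]. So we can glue two such manifolds along cusps with $\lambda$ as close to $\sqrt2\pi$ as we like, and double the result along its remaining boundary, if any. This completes the proof of 5.2.

\section{A solution on $\Sigma\times\mathbb S^1$ with a permanent neck}

{\bf 6.1 Theorem.} {\it Let $\Sigma$ be a closed oriented surface of genus $\mathrm g\ge2$. There is a warped product metric on $\Sigma\times\mathbb S^1$ whose Ricci flow is smooth for all time, has diameter at least $c_0\sqrt t\log t$ for large $t$, and has a blowdown limit $\SS(d_S,a)$ with $a<1$.}

The idea is to give the fibres different lengths on the two sides of a thin collar. The collar then closes up too quickly for these lengths to even out.

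Write $\hat g=h+e^{2v-2\tau}d\theta^2$. After the same modification as in 3.4, the flow is
$$\partial_\tau h=-2(K+1)h+2\,dv\otimes dv,\qquad\partial_\tau v=\triangle v .$$
We use the following facts from [L-S, Theorem 1.1(ii) and \S 2.2]. The solution exists for all time. The conditions $|v|\le1$ and $S:=2K-|\nabla v|^2\ge-2$ are preserved. The energy $E=\int|\nabla v|^2$ satisfies
$$E'=-\mathcal D,\qquad\mathcal D=\int|\nabla v|^4+2(\triangle v)^2 .$$
We assume the two conditions from now on. The area form then decreases, at the rate $S+2$. The excess area $\alpha=\mathrm{Area}-2\pi|\chi(\Sigma)|=\int(K+1)$ satisfies $\alpha'=E-2\alpha\le0$.

{\bf 6.2 Lemma.} {\it If $E+\alpha\le1$ at $\tau=0$, then $\int_0^\infty E\,d\tau\le C(E(0)+\alpha(0))^{2/5}$, where $C$ depends only on the genus.}

{\it Proof.} Let $h_0$ be the hyperbolic metric conformal to $h$. Since $K\ge-1$, the maximum principle gives $h\ge h_0$. So the $h$-area of any set exceeds its $h_0$-area by at most $\alpha$.

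Divide $\R$ into intervals of length $r=E^{1/5}$. Call an interval heavy if its preimage under $v$ has $h_0$-area greater than $4E/r^2$. Take the function of $v$ which equals one on a heavy interval and falls linearly to zero across its two neighbours. As the energy is conformally invariant, its Rayleigh quotient for $h_0$ is less than $\frac14$. The metric $h_0$ has at most $4\mathrm g-2$ eigenvalues below $\frac14$ [Bu, \S 8.1]. Hence there are at most $3(4\mathrm g-2)$ heavy intervals.

Let $\psi$ be a primitive of the characteristic function of their union, with $|\psi|\le Cr$. The energy on their preimage equals $-\int\psi(v)\triangle v\le Cr\mathcal D^{1/2}$. The rest of $\Sigma$ has area at most $CE/r^3+\alpha$. Applying the Cauchy-Schwarz inequality there, we get
$$E\le C\big(E^{1/5}+\alpha^{1/2}\big)\mathcal D^{1/2}.$$
If $\alpha\le E$, this gives $\mathcal D\ge c_0E^{8/5}$. If $\alpha\ge E$, then $\alpha'\le-\alpha$. In both cases $(E+\alpha)'\le-c_1(E+\alpha)^{8/5}$, and the lemma follows by integration.

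{\bf 6.3} {\it Proof of the theorem.} Take a hyperbolic metric $h_0$ with a separating closed geodesic of small length $\ell$. Let $v$ equal $+1$ on one side and $-1$ on the other, interpolating with bounded gradient within distance one of the geodesic. Then $E=O(\ell)$. Solve
$$\triangle\phi=e^{2\phi}-1-\tfrac12|\nabla v|^2$$
with respect to $h_0$, using constants as sub- and supersolutions. The initial metric $h=e^{2\phi}h_0$ has $S\equiv-2$, and so $\alpha=E/2$. Along the flow
$$\frac d{d\tau}\int(1-v^2)\le2E,\qquad\Big|\frac d{d\tau}\int v\Big|\le-\alpha' .$$
By Lemma 6.2, if $\ell$ is small, then for all time $\alpha$ and $\int(1-v^2)$ are as small as we like, while both integrals $\int(1\pm v)$ are at least $2\pi$.

By 3.3, at late times each component of the complement of the necks lies over an approximate truncated hyperbolic surface. This surface has area at least $2\pi-o(1)$, and $v$ is nearly constant on it. That constant must be within $\frac14$ of $+1$ or $-1$. By the Gauss-Bonnet formula the necks have total area at most $\alpha+o(1)$ in $\Sigma$, so both signs occur.

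Thus some neck has $v\ge\frac34$ at one end and $v\le-\frac34$ at the other. By continuity this remains true as long as the neck exists. By 3.3, at late times $v$ is nearly constant on any neck where $\de$ is bounded away from zero. So our neck lives forever, and $\min\de\to0$ on it.

Both of its ends have type (S), with the same fibre. Hence Lemma 5.3 applies, with $d=d_S$ and $V=v+\mathrm{const}+o(1)$. The limits at the critical point of $U$ are solitons $\SS(d_S,a)$ of width at least $\frac32$. So $a\le a_1$ for a constant $a_1<1$.

Consequently $\min U\le(a_1+o(1))\tau$, whereas $U=\tau+O(1)$ at the ends. Since $U_s$ is bounded, the critical point is at distance at least $c_0\tau$ from both ends. Returning from $\hat g$ to $g$, we obtain the lower bound for the diameter.

\section*{References}

[A] S.Angenent. The zero set of a solution of a parabolic equation. J. Reine Angew. Math. 390 (1988), 79-96.

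[B] R.Bamler. Long-time behavior of 3-dimensional Ricci flow: Introduction, and parts A-D. Geom. Topol. 22 (2018). The numbering is that of arXiv:1411.6658.

[Bu] P.Buser. Geometry and spectra of compact Riemann surfaces. Birkh\"auser, 1992.

[D-P] V.Dang, J.Purcell. Cusp shape and tunnel number. Proc. Amer. Math. Soc. 147 (2019), 1351-1366.

[E-H] K.Ecker, G.Huisken. Mean curvature evolution of entire graphs. Ann. of Math. 130 (1989), 453-471.

[F-I-N] M.Feldman, T.Ilmanen, L.Ni. Entropy and reduced distance for Ricci expanders. J. Geom. Anal. 15 (2005), 49-62.

[L 1] J.Lott. Dimensional reduction and the long-time behavior of Ricci flow. Comment. Math. Helv. 85 (2010), 485-534.

[L 2] J.Lott. Under Ricci flow, a 3-torus goes flat. arXiv:2608.30027.

[L-S] J.Lott, N.Sesum. Ricci flow on three-dimensional manifolds with symmetry. Comment. Math. Helv. 89 (2014), 1-32.

[M] L.Modica. A gradient bound and a Liouville theorem for nonlinear Poisson equations. Comm. Pure Appl. Math. 38 (1985), 679-684.

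[N] B.Nimershiem. Isometry classes of flat 2-tori appearing as cusps of hyperbolic 3-manifolds are dense in the moduli space of the torus. Low-dimensional topology (Knoxville, 1992), International Press, 1994.

[P 1] G.Perelman. The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159.

[P 2] G.Perelman. Ricci flow with surgery on three-manifolds. arXiv:math/0303109.

[R] D.Ramos. An asymptotically cusped three dimensional expanding gradient Ricci soliton. arXiv:1211.4513.

[T] A.Thompson. Inhomogeneous deformations of Einstein solvmanifolds. arXiv:2305.05923.

[W] X.-J.Wang. Convex solutions to the mean curvature flow. Ann. of Math. 173 (2011), 1185-1239.

\end{document}
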